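\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\la}{\lambda}
\newcommand{\back}{\backslash}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

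\title[Borcherds Lifts of Rank Two]{Borcherds Lifts of Rank Two and a Coherent Theta Correspondence for Unitary Shimura Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Funke and Millson \cite{FM} derive the theorem of Hirzebruch and Zagier from the geometric theta correspondence. Two devices carry their argument: a singular primitive for the Kudla--Millson form, and a mapping cone which keeps track of a form together with a primitive. In this paper we apply both to the Dolbeault complex of a Shimura variety for $U(p,q)$. We obtain a theta correspondence for coherent cohomology and determine its linear relations. For $q=2$ each relation gives a reflexive sheaf of rank two with a section vanishing on special cycles.

\subsubsection*{The criterion of Borcherds}

On a Shimura variety for $O(n,2)$ the basic special cycles are divisors. Borcherds \cite{B98,B99} constructed meromorphic modular forms with prescribed zeros and poles along them, and also, by an additive lift, forms with prescribed principal parts. In both cases the construction works when the data annihilate a space of elliptic modular forms.

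For $U(p,q)$ the smallest codimension of a special cycle is $q$. The generating series is modular in cohomology \cite{KM90}, and its relations give Green currents \cite{FH}. For $q\ge2$, however, there are no special divisors on which a meromorphic function could have its zeros or poles. We ask which holomorphic objects take its place.

\subsubsection*{The main results}

Let $V$ be a hermitian space of dimension $m=p+q$ over a CM extension $E/F$. We assume that $V$ has signature $(p,q)$ at one real place and is positive definite at the others. Let $X$ be the associated Shimura variety, $S$ its tautological bundle of rank $q$, and $\la=\det S$. For $a\ge0$ put $\VV_a=\Sym^aS\otimes\la$.

A vector $x\in V$ defines a section $s_x$ of $S^\vee$ on the symmetric space, and its zeros form the special cycle of $x$. Along that cycle there is a canonical local cohomology class $\kappa_x$ with values in $\VV_a$. For $a=0$ it is the residue symbol $1/(s_1\cdots s_q)$ in the components of $s_x$. Fix a lattice $L$ with dual $L^\#$. Summing over the vectors of norm $t$, weighted by a function $\varphi$ on $L^\#/L$, we get a class $\kappa(t,\varphi)$. A \emph{principal part} is a finite family $P=(\varphi_t)$ indexed by totally positive $t$, and $\kappa(P)=\sum_t\kappa(t,\varphi_t)$.

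Let $\mathbf S_L$ be the space of vector-valued Hilbert cusp forms of weight $(p-a,m,\dots,m)$ defined in Section~\ref{modular}. We write $c_\Phi(t,\varphi)$ for the Fourier coefficients of $\Phi\in\mathbf S_L$, and $\{P,\Phi\}=\sum_tc_\Phi(t,\varphi_t)$.

\begin{theorem}[Theorem~\ref{modularity}]\label{A}
Let $F\ne\Q$. The series $\sum_{t\gg0}[\kappa(t,\cdot)]\,e(t\tau)$ is the Fourier expansion of an element of $H^q(X,\VV_a)\otimes\mathbf S_L$.
\end{theorem}

The weight $p-a$ is smaller than the weight $p+q$ of the Kudla--Millson series, and it may be one. Our second result says that modularity accounts for all the relations. It needs the following local condition.
\begin{itemize}
\item[$(*)$] At every finite place of $F$, the lattice $L$ has a self-dual orthogonal summand of rank at least $8$.
\end{itemize}
Every $V$ of dimension at least $10$ contains such lattices.

\begin{theorem}[Theorem~\ref{criterion}]\label{B}
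Let $F\ne\Q$ and assume $(*)$. The class $[\kappa(P)]\in H^q(X,\VV_a)$ vanishes if and only if $\{P,\Phi\}=0$ for all $\Phi\in\mathbf S_L$.
\end{theorem}

Let $Z$ be the union of the cycles occurring in $P$. The vanishing of $[\kappa(P)]$ means that some class in $H^{q-1}(X\setminus Z,\VV_a)$ has exactly the singularities $\kappa(P)$. Thus Theorem~\ref{B} solves the additive Cousin problem along special cycles in every signature.

\subsubsection*{Sheaves of rank two}

Now take $q=2$ and $a=0$. Along the cycle of $x$ the class $\kappa(P)$ is a constant multiple $c_P(x)\kappa_x$. Let $Z(P)$ be the reduced union of the cycles with $c_P(x)\ne0$.

\begin{theorem}\label{C}
Let $F\ne\Q$ and assume $(*)$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\{P,\Phi\}=0$ for all $\Phi\in\mathbf S_L$.
\item[(ii)] There is a reflexive sheaf $\EE$ of rank two and an exact sequence
\[
0\to\OO_X\xrightarrow{\ \sigma\ }\EE\to\II_{Z(P)}\otimes\la^{-1}\to0
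\]
such that, along the smooth locus of $Z(P)$, the sheaf $\EE$ is locally free and $\det(ds_x)=c_P(x)\det(d\sigma)$.
\end{enumerate}
On a connected component of $X$ which meets $Z(P)$, the sheaf $\EE$ determines $Z(P)$, and it determines the numbers $c_P(x)$ up to a common factor. Its deformations are unobstructed, and all of them are extensions of the same form.
\end{theorem}

So the section $\sigma$ plays the role of the meromorphic form, and the coefficients of $P$ prescribe its Jacobians. Over $\Q$ the input can be a weakly holomorphic modular form, as in the work of Borcherds.

\begin{theorem}[Theorem~\ref{weakly}]\label{D}
Let $F=\Q$, and let $P$ be the principal part of a weakly holomorphic form of weight $2-p+a$ for the Weil representation of $L$. Then $[\kappa(P)]=0$. If $q=2$ and $a=0$, then (ii) of Theorem~\ref{C} holds with a coherent analytic sheaf $\EE$.
\end{theorem}

\subsubsection*{What remains open}

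The result one would most like to have for $q\ge2$ is Kudla's conjecture that the generating series of special cycles is modular in the Chow group. See the survey \cite{GT}, and \cite{Raum} for the case $q=1$ over imaginary quadratic fields. We do not prove this conjecture, and our theorems do not imply it. It would be the analogue of the multiplicative lift of Borcherds, whereas we construct the analogue of the additive lift. We also note that $\sigma$ destabilizes $\EE$, and that we prove no converse to Theorem~\ref{D}.

\subsubsection*{Relation to earlier work}

For $q=1$, Theorem~\ref{D} is the unitary version of \cite[Theorem~14.3]{B98}. Converse theorems for divisors go back to Bruinier \cite{Br}. The use of an inner product formula to prove such a theorem is due to Bruinier and Funke \cite{BF}, and the formula we need is that of Rallis, in the form given by Li \cite{Li}.

Our Schwartz forms are Dolbeault analogues of the Mathai--Quillen forms, which Garcia \cite{Garcia} used to construct the Kudla--Millson forms. The passage from residues to sheaves is Serre's construction; see \cite{GH} for its relation to the residue theorem and \cite{Ha} for the reflexive version. Ma \cite{Ma} studies a different extension to higher codimension, using Borcherds products on special subvarieties of orthogonal type. As far as we know, Theorems~\ref{A}--\ref{D} are new for $q\ge2$.

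\section{The Shimura variety and the modular forms}

\subsection{The symmetric space and its arithmetic quotient}

Let $F$ be totally real of degree $d$ and let $E/F$ be a CM extension. We extend the real embeddings of $F$ to embeddings $\iota_1,\dots,\iota_d$ of $E$. The hermitian form $(\,,\,)$ on $V$ is linear in the first variable. It has signature $(p,q)$ at $\iota_1$, with $p,q\ge1$, and is positive definite at the other places. Put $G=U(V)$.

Let $D$ be the space of negative $q$-planes in $V_1=V\otimes_{E,\iota_1}\C$. The tautological bundle $S$ on $D$ carries the positive metric $\langle\,,\,\rangle=-(\,,\,)$. For $x\in V_1$ and $z\in D$ write $x=x^++y$ with $y\in z$ and $x^+\perp z$. Then
\[
s_x=-(\,\cdot\,,x)|_z=\langle\,\cdot\,,y\rangle
\]
is a holomorphic section of $S^\vee$. We denote its zero locus by $D_x$. For $x\ne0$ this locus is nonempty exactly when $(x,x)>0$. In that case it is smooth of codimension $q$, and $ds_x$ identifies its normal bundle with $S^\vee$. If $x$ and $x'$ are linearly independent, then $D_x\cap D_{x'}$ is empty or has codimension $2q$. The majorant
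\begin{equation}\label{majorant}
\Tr_{F/\Q}(x,x)+2|y|^2
\end{equation}
is positive definite on $V\otimes_\Q\R$.

Let $L\subset V$ be an $\OO_E$-lattice on which $(x,x)$ takes values in the inverse different of $F$. Let $L^\#$ be its dual for $\Tr_{E/\Q}(\,,\,)$. The word self-dual in $(*)$ refers to this pairing, and rank means rank over $\OO_E\otimes\OO_{F_v}$. If $m\ge10$, every local space $V_v$ contains four hyperbolic planes. Hence $(*)$ can be arranged by changing any lattice at finitely many places.

Let $S_L$ be the space of functions on $L^\#/L$, viewed as Schwartz functions on $V(\A_f)$. Choose a neat compact open subgroup $K\subset G(\A_f)$ which preserves $L$ and acts trivially on $L^\#/L$. We set
\[
X=G(F)\back D\times G(\A_f)/K.
\]
The bundles $S$, $\la$ and $\VV_a$ descend to $X$. If $d>1$, then $X$ is projective and $\la$ is ample. We fix $a\ge0$ and write
\[
r=q+a,\qquad k=p-a.
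\]

\subsection{The modular forms}\label{modular}

Let $H=U(1,1)$ be the quasi-split unitary group over $F$. It contains $\SL_2$ and the elements $\mathbf m(b)=\operatorname{diag}(b,\bar b^{-1})$. Choose a unitary Hecke character $\chi$ of $E$ whose restriction to $F$ is the $m$-th power of the quadratic character of $E/F$. With the standard additive character, it defines a Weil representation $\omega$ of $H(\A)$ on $\mathcal S(V(\A))$. This commutes with the linear action of $G(\A)$, and
\[
\omega(\mathbf m(b))\phi(x)=\chi(b)\,|b|_E^{m/2}\,\phi(bx).
\]
At a finite place $v$ let $K'_v$ be generated by $\SL_2(\OO_{F_v})$ and the $\mathbf m(b)$ with $b$ a unit. Then $K'=\prod_vK'_v$ preserves $S_L$.

Let $K'_\infty$ be the standard maximal compact subgroup of $H_\infty$. Take a Gaussian on $V\otimes\R$, and multiply it by a holomorphic polynomial on $V_1$ of degree $q$ in $x^+$ and degree $a$ in $y$. Such a polynomial is harmonic in both sets of variables. So the product is an eigenvector of $K'_\infty$, and its character $\mathbf k$ has weight
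\[
\big((p+q)-(q+a),m,\dots,m\big)=(k,m,\dots,m)
\]
on $\operatorname{SO}(2)^d$.

Let $\mathcal A$ be the space of cusp forms on $H(F)\back H(\A)$ which have type $\mathbf k$ and are killed by the lowering operators. We define
\[
\mathbf S_L=\Hom_{K'}(S_L,\mathcal A).
\]
This space is finite-dimensional, and it is zero if $k\le0$. Restricted to $\SL_2(F\otimes\R)$, the form $\Phi(\varphi)$ gives a holomorphic function $\sum_{t\gg0}c_\Phi(t,\varphi)e(t\tau)$ on $\mathbb H^d$. Here $e(t\tau)=\exp(2\pi i\sum_j\iota_j(t)\tau_j)$.

\section{Cohomology with supports}

\subsection{The mapping cone}\label{cone}

Let $Z$ be a closed analytic subset of pure codimension $q$ in a complex manifold $M$, and let $\VV$ be a vector bundle. The sheaves $\mathcal H^i_Z(\VV)$ vanish for $i<q$. Therefore $H^q_Z(M,\VV)=H^0(M,\mathcal H^q_Z(\VV))$, and a class with supports is determined locally.

We compute $H^q_Z$ from the mapping cone of the restriction of Dolbeault complexes. A class is represented by a pair $(\beta,\gamma)$. Here $\beta$ is a closed $(0,q)$-form on $M$, and $\gamma$ is a $(0,q-1)$-form on $M\setminus Z$ with $\dbar\gamma=\beta$. The pair $(\dbar\mu,\mu)$ represents zero if $\mu$ is smooth on $M$. The image of $(\beta,\gamma)$ in $H^q(M,\VV)$ is $[\beta]$. The coboundary
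\[
\delta:H^{q-1}(M\setminus Z,\VV)\to H^q_Z(M,\VV)
\]
sends $[\gamma]$ to $[0,\gamma]$.

\subsection{The residue classes}

Choose a local holomorphic frame $e_1,\dots,e_q$ of $S$. Put $\mathbf e=e_1\wedge\dots\wedge e_q$ and $s_\mu=s_x(e_\mu)$, and write $y=\sum y_\mu e_\mu$. Then $|y|^2=\sum s_\mu y_\mu$. The \v Cech cocycle
\begin{equation}\label{cech}
\sum_{i_1+\dots+i_q=a}\frac{e_1^{i_1}\cdots e_q^{i_q}\otimes\mathbf e}{s_1^{i_1+1}\cdots s_q^{i_q+1}}
\end{equation}
defines a class on the complement of $D_x$. We let $\kappa_x\in H^q_{D_x}(D,\VV_a)$ be its coboundary. The next lemma shows in particular that this does not depend on the frame.

The following $\la$-valued forms are independent of the frame:
\begin{align*}
\Omega&=\dbar y_1\wedge\dots\wedge\dbar y_q\otimes\mathbf e,\\
\Psi&=\sum_\mu(-1)^{\mu-1}y_\mu\,\dbar y_1\wedge\cdots\widehat{\dbar y_\mu}\cdots\wedge\dbar y_q\otimes\mathbf e.
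\end{align*}
We have $\dbar\Psi=q\Omega$ and $\dbar y_\nu\wedge\Psi=y_\nu\Omega$. Since the $s_\mu$ are holomorphic, it follows that
\begin{equation}\label{euler}
\dbar(y^a\Psi)=r\,y^a\Omega,\qquad \dbar|y|^2\wedge\Psi=|y|^2\Omega.
\end{equation}

\begin{lemma}\label{kernel}
The form $B_x=y^a\Psi/|y|^{2r}$ is $\dbar$-closed off $D_x$. It represents a nonzero multiple of \eqref{cech}, and the factor depends only on $q$ and $a$.
\end{lemma}

\begin{proof}
The form is closed by \eqref{euler}. Its definition makes sense for the tautological section on the total space of $S^\vee$, and multiplying the section by a function $c$ multiplies $B_x$ by $c^{-r}$. So $B_x$ is the pullback of a closed form on the bundle of lines $\mathbb P(S^\vee)$, with values in $\OO(-r)\otimes\VV_a$.

The only nonzero direct image of this sheaf is in degree $q-1$, and it equals $\operatorname{End}(\Sym^aS)$. The cocycle \eqref{cech} corresponds to the identity. On each fiber our form is invariant under the unitary group, so it corresponds to a scalar depending only on $q$ and $a$. To see that the scalar is nonzero, take an orthonormal frame of the fiber and pair with $s_1^a$. The coefficient of $e_1^a$ is then a nonzero multiple of the integral of $|y_1|^{2a}/|y|^{2a}$ over $\mathbb P^{q-1}$.
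\end{proof}

For $t\gg0$ and $\varphi\in S_L$ we define a class on $D\times\{g\}$ by
\[
\kappa(t,\varphi)=\sum_{x\in V,\ (x,x)=t}\varphi(g^{-1}x)\,\kappa_x.
\]
The sum is locally finite by \eqref{majorant}, so it descends to a class with supports on $X$. The same definition applies to every $K$-invariant Schwartz function $\varphi$. Square brackets denote the image in $H^q(X,\VV_a)$.

\section{Special cycles and sheaves of rank two}

In this section $q=2$, $a=0$ and $p\ge2$. For $b\in E^\times$ we have $s_{bx}=\bar b\,s_x$, and hence $\kappa_{bx}=\bar b^{-2}\kappa_x$. So the coefficient of $\kappa_x$ in $\kappa(P)$ on $D\times\{g\}$ is the finite sum
\begin{equation}\label{coefficient}
c_P(x)=\sum_{b\in E^\times}\bar b^{-2}\,\varphi_{(bx,bx)}(g^{-1}bx).
\end{equation}
Write $Z=Z(P)$. Locally $Z$ is a finite union of the $D_x$, so its singular locus has codimension at least two in $Z$. Its normalization $\tilde Z$ is a disjoint union of smooth quotients of the $D_x$.

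\subsection{The Serre construction}

\begin{proposition}\label{serre}
Statement (ii) of Theorem~\ref{C} holds if and only if $[\kappa(P)]=0$ in $H^2(X,\la)$.
\end{proposition}

\begin{proof}
The Koszul resolution defined by $s_x$ gives a generator of $\sExt^2(\OO_{D_x},\la)$, whose image in local cohomology is $\kappa_x$. Adding these generators with the coefficients \eqref{coefficient}, we obtain
\[
\xi\in H^0(X,\sExt^2(\OO_Z,\la))=\Ext^2(\OO_Z,\la).
\]
Its image in $H^2(X,\la)$ is $[\kappa(P)]$. The exact sequence
\[
0\to H^1(X,\la)\to\Ext^1(\II_Z,\la)\to\Ext^2(\OO_Z,\la)\to H^2(X,\la)
\]
shows that $[\kappa(P)]=0$ if and only if $\xi$ comes from an extension of $\II_Z$ by $\la$.

Suppose that it does, and let $\EE$ be the extension tensored with $\la^{-1}$. At a smooth point of $Z$ the section $\xi$ generates $\sExt^2(\OO_Z,\la)$. By Serre's lemma, $\EE$ is free there and the extension is the Koszul sequence of $\sigma$. The transformation law for residue symbols gives
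\begin{equation}\label{jacobian}
\xi=\frac{\det(ds_x)}{\det(d\sigma)}\,\kappa_x,
\end{equation}
up to a universal sign, which we absorb into the identification $\det\EE\simeq\la^{-1}$.

It remains to check reflexivity at a prime containing the ideal of the singular locus of $Z$. There the local ring of $Z$ is reduced of positive dimension, so it has depth at least one. Hence $\II_Z$ and $\EE$ have depth at least two. As $\EE$ is torsion-free and is free at all other primes, it is reflexive.

Conversely, an extension as in (ii) defines a section of $\sExt^2(\OO_Z,\la)$. By \eqref{jacobian} it agrees with $\xi$ on the smooth locus of $Z$. This sheaf has no sections supported in codimension greater than two, so the two sections are equal. Thus $\xi$ comes from an extension.
\end{proof}

\subsection{Deformations}

\begin{proposition}\label{deform}
Assume $d>1$, and replace $X$ by a connected component which meets $Z$. Let $\EE$ be as in Theorem~\ref{C}(ii).
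\begin{enumerate}
\item[(i)] The sheaf $\EE$ determines $Z$, and it determines the $c_P(x)$ up to a common factor.
\item[(ii)] Every flat deformation of $\EE$ over a local Artin $\C$-algebra $R$ is an extension of $\II_Z\otimes\la^{-1}\otimes R$ by $\OO_X\otimes R$. The deformations of $\EE$ are unobstructed.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\la$ is ample, $H^0(X,\II_Z\otimes\la^{-1})=0$. So $\sigma$ spans $H^0(X,\EE)$, and (i) follows from \eqref{jacobian}.

For (ii) we prove two vanishing statements. The group $SU(p,2)$ has Kazhdan's property (T), so $H^1(X,\OO_X)=0$. Kodaira vanishing gives $H^1(X,\la^{-1})=0$. Also $H^0(Z,\la^{-1})=0$, because $Z$ is reduced and has no isolated points. It follows that $H^1(X,\II_Z\otimes\la^{-1})=0$, and hence
\[
H^1(X,\EE)=0.
\]

Next consider the exact sequence
\[
\Hom(\II_Z,\OO_Z)\to\Ext^1(\II_Z,\II_Z)\to\Ext^1(\II_Z,\OO_X).
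\]
Restrict to the smooth locus of $Z$ and extend to $\tilde Z$ by Hartogs' theorem. This embeds the first group in $H^0(\tilde Z,S^\vee)$. Since $H^1(X,\OO_X)=0$, the last group embeds in $H^0(X,\sExt^2(\OO_Z,\OO_X))$, and so in $H^0(\tilde Z,\la^{-1})$. Both $S^\vee$ and $\la^{-1}$ are Hermite--Einstein of negative degree on each component of $\tilde Z$, so they have no sections. Therefore
\[
\Ext^1(\II_Z,\II_Z)=0.
\]

By the first vanishing statement, $\sigma$ lifts to any deformation of $\EE$. The cokernel of the lift is a flat deformation of $\II_Z\otimes\la^{-1}$, and it is trivial by the second. The deformation is thus given by an element of $\Ext^1(\II_Z,\la)\otimes R$. Such an element lifts along any surjection $R'\to R$.
\end{proof}

\section{Schwartz forms}

\subsection{The singular primitive}

For $x\in V_1$ and $v>0$ we define $\VV_a$-valued forms on $D$ by
\[
\beta_v(x)=v^re^{-4\pi v|y|^2}y^a\Omega,\qquad
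\psi_v(x)=v^{r-1}e^{-4\pi v|y|^2}y^a\Psi.
\]
By \eqref{euler},
\begin{equation}\label{transgression}
\dbar\psi_v(x)=v^{r-1}(r-4\pi v|y|^2)e^{-4\pi v|y|^2}y^a\Omega=\frac{\partial}{\partial v}\beta_v(x).
\end{equation}
For $x\ne0$ we put, on $D\setminus D_x$,
\[
\tilde\psi_v(x)=-\int_v^\infty\psi_w(x)\,dw.
\]

\begin{proposition}\label{pair}
The form $\beta_v(x)$ is $\dbar$-closed, and $\dbar\tilde\psi_v(x)=\beta_v(x)$ off $D_x$. The pair $(\beta_v(x),\tilde\psi_v(x))$ represents $c_0\kappa_x$, where $c_0\ne0$ depends only on $q$ and $a$.
\end{proposition}

\begin{proof}
The form $\mu=\int_0^v\psi_w(x)\,dw$ is smooth on $D$, and $\dbar\mu=\beta_v(x)$ by \eqref{transgression}. Moreover
\[
\tilde\psi_v(x)-\mu=-\int_0^\infty\psi_w(x)\,dw=-\Gamma(r)(4\pi)^{-r}B_x.
\]
The claims now follow from Lemma~\ref{kernel} and Section~\ref{cone}.
\end{proof}

\subsection{The adjoint identity}

For $\tau=u+iv\in\mathbb H$ we set
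\[
\phi(x,\tau)=\beta_v(x)\,e(\tau(x,x)),\qquad \phi'(x,\tau)=v^2\psi_v(x)\,e(\tau(x,x)).
\]
Choose orthonormal coordinates $x^+=(x_\alpha)$ and $y=(y_\mu)$ at a point $z_0\in D$. A nearby point is the graph of a matrix $(Z_{\alpha\mu})$. In the corresponding holomorphic frame of $S$, the coordinate $y_\mu$ changes to first order by $-\sum_\alpha x_\alpha\bar Z_{\alpha\mu}$. So at $z_0$ we have
\[
\dbar y_\mu=-A_\mu,\qquad A_\mu=\sum_\alpha x_\alpha\,d\bar Z_{\alpha\mu}.
\]
Let $A=A_1\wedge\dots\wedge A_q$, and let $A^{(\mu)}$ be the same product with $A_\mu$ omitted. Put $\mathcal G=e(\tau|x^+|^2-\bar\tau|y|^2)$. Up to sign,
\begin{equation}\label{basepoint}
\phi=v^ry^aA\,\mathcal G\otimes\mathbf e,\qquad
\phi'=v^{r+1}y^a\sum_\mu(-1)^{\mu-1}y_\mu A^{(\mu)}\,\mathcal G\otimes\mathbf e.
\end{equation}
The polynomials here are holomorphic, of degrees $(q,a)$ and $(q-1,a+1)$ in $(x^+,y)$. Thus $\phi$ and $\phi'$ come from Schwartz forms of weights $k$ and $k-2$ under the Weil representation.

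Equation \eqref{transgression} says that the lowering operator sends $\phi$ to $\dbar\phi'$. There is a companion identity for the raising operator $R=2i\,\partial/\partial\tau+(k-2)/v$.

\begin{proposition}\label{adjoint}
The form $\dbar^*\phi$ is a constant multiple of $R\phi'$.
\end{proposition}

\begin{proof}
By equivariance we may compute at $z_0$. There $\dbar^*$ is a constant multiple of $\sum_{\alpha,\mu}\iota_{\alpha\mu}X_{\alpha\mu}$. The operator $\iota_{\alpha\mu}$ removes $d\bar Z_{\alpha\mu}$, and $X_{\alpha\mu}$ is the action of $\partial/\partial Z_{\alpha\mu}$ on functions of $x$:
\[
X_{\alpha\mu}=-y_\mu\frac{\partial}{\partial x_\alpha}-\bar x_\alpha\frac{\partial}{\partial\bar y_\mu}.
\]
We have $X_{\alpha\mu}\mathcal G=4\pi v\,y_\mu\bar x_\alpha\mathcal G$ and $\iota_{\alpha\mu}A=(-1)^{\mu-1}x_\alpha A^{(\mu)}$. Since $A^{(\mu)}$ is homogeneous of degree $q-1$,
\[
\sum_\alpha\Big(4\pi v\bar x_\alpha-\frac{\partial}{\partial x_\alpha}\Big)\big(x_\alpha A^{(\mu)}\big)=\big(4\pi v|x^+|^2-(m-1)\big)A^{(\mu)}.
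\]
By \eqref{basepoint}, $\dbar^*\phi$ is therefore a constant multiple of
\[
\Big(\frac{m-1}{v}-4\pi|x^+|^2\Big)\phi'.
\]
This expression equals $R\phi'$, because $(r+1)+(k-2)=m-1$.
\end{proof}

\section{The generating series of the residue classes}

\subsection{The theta series}

Let $\phi_\infty$ be the Schwartz form $\phi(\cdot,i)$, tensored with the Gaussians at $\iota_2,\dots,\iota_d$. For $h\in H(\A)$ and a $K$-invariant Schwartz function $\varphi$ on $V(\A_f)$, put
\[
\theta(h;\varphi)=\sum_{x\in V}\omega(h)(\phi_\infty\otimes\varphi)(x).
\]
On $D\times\{g\}$ the function $\varphi$ is evaluated at $g^{-1}x$; we omit $g$ from the notation. This is a closed $\VV_a$-valued $(0,q)$-form on $X$. By Poisson summation it is automorphic in $h$, and it has type $\mathbf k$. On $\mathbb H^d$ it becomes
\begin{equation}\label{expansion}
\theta(\tau;\varphi)=\sum_{t\in F}\theta_t(v_1;\varphi)\,e(t\tau),\qquad
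\theta_t(v;\varphi)=\sum_{(x,x)=t}\varphi(x)\beta_v(x).
\end{equation}
We define $\theta'$ in the same way from $\phi'$.

\begin{lemma}\label{coefficients}
For $t\gg0$ we have $[\theta_t(v;\varphi)]=c_0[\kappa(t,\varphi)]$. For all other $t$ the form $\theta_t(v;\varphi)$ is $\dbar$-exact.
\end{lemma}

\begin{proof}
The vector $x=0$ does not contribute, since $\beta_v(0)=0$. Consider
\[
\tilde\psi_t=\sum_{x\ne0,\ (x,x)=t}\varphi(x)\,\tilde\psi_v(x).
\]
Fix a compact subset of $D$. By \eqref{majorant}, only finitely many of these $x$ satisfy $|y|\le1$ somewhere on it. The remaining terms are smooth there and decay like a Gaussian, together with all their derivatives. Hence $(\theta_t,\tilde\psi_t)$ is a cocycle in the mapping cone.

Locally, the remaining terms form a pair $(\dbar\mu,\mu)$ with $\mu$ smooth. So the cocycle represents $c_0\kappa(t,\varphi)$, by Proposition~\ref{pair}. If $t$ is not totally positive, all the $D_x$ are empty, and $\tilde\psi_t$ is a smooth primitive of $\theta_t$.
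\end{proof}

\begin{theorem}\label{modularity}
Let $d>1$. The map $\Theta:\varphi\mapsto[\theta(\cdot\,;\varphi)]$ is an element of $H^q(X,\VV_a)\otimes\mathbf S_L$. Its Fourier coefficients are the classes $c_0[\kappa(t,\varphi)]$.
\end{theorem}

\begin{proof}
Since $X$ is compact, passing to cohomology is continuous and commutes with the Fourier expansion. Apply Lemma~\ref{coefficients} to $\omega(h_f)\varphi$ for every $h_f\in H(\A_f)$. It shows that the coefficients of $[\theta]$ are independent of $v$ and vanish unless $t\gg0$. So $[\theta(\cdot\,;\varphi)]$ is holomorphic and cuspidal. The identity $\theta(hh_f;\varphi)=\theta(h;\omega(h_f)\varphi)$ gives the equivariance under $K'$.
\end{proof}

\begin{example}
Let $d>1$, $q=2$ and $a=0$. Assume $(*)$, and assume that the only roots of unity in $E$ are $\pm1$. Call $x\in L$ primitive if $Ex\cap L^\#=\OO_Ex$. By $(*)$, the proportion of $L$ which lies in $\mathfrak pL^\#$ is at most $N(\mathfrak p)^{-8}$, so the primitive vectors have positive density. We can therefore choose primitive vectors $x_1,x_2,\dots$ such that the $t_j=(x_j,x_j)$ are totally positive and have strictly increasing absolute norms.

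Let $P$ have components $\varphi_{t_j}=\alpha_j1_L$ for $j\le J$, with $\alpha_J\ne0$. Then \eqref{coefficient} gives $c_P(x_J)=2\alpha_J$, so $Z(P)$ is nonempty. Any $\dim\mathbf S_L+1$ of the $t_j$ support a nonzero $P$ which annihilates $\mathbf S_L$. By Theorem~\ref{modularity} and Proposition~\ref{serre}, we obtain infinitely many sheaves $\EE$ with different zero loci.
\end{example}

\subsection{The lift of weakly holomorphic forms}

Let $F=\Q$. A weakly holomorphic form of weight $2-k$ is a holomorphic function $f=\sum_{n\gg-\infty}f_ne(n\tau)$ on $\mathbb H$, with values in $S_L$, such that
\[
f(\gamma\tau)=j(\gamma,\tau)^{2-k}\omega(\gamma)f(\tau)
\]
for all $\gamma\in\SL_2(\Z)\subset K'$. Its principal part is $P=(f_{-t})_{t>0}$.

\begin{theorem}\label{weakly}
For such a principal part, $[\kappa(P)]=0$ in $H^q(X,\VV_a)$.
\end{theorem}

\begin{proof}
The function $\theta(\tau;f(\tau))$ has weight two for $\SL_2(\Z)$. By \eqref{transgression}, its $\bar\tau$-derivative is $\frac i2v^{-2}\,\dbar\theta'(\tau;f(\tau))$. Let $\mathcal F_1$ be the standard fundamental domain truncated at height one. Stokes' theorem gives
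\[
\sum_n\theta_{-n}(1;f_n)=\dbar\int_{\mathcal F_1}\theta'(\tau;f(\tau))\,\frac{du\,dv}{v^2}.
\]
The terms with $n<0$ represent $c_0[\kappa(P)]$, by Lemma~\ref{coefficients}. The sum of the other terms has the primitive
\[
\sum_{x\ne0,\ (x,x)\le0}f_{-(x,x)}(x)\,\tilde\psi_1(x).
\]
This series converges locally uniformly with all derivatives. Indeed, for $(x,x)=-n\le0$ the quantity $|y|^2$ is at least $n$ and at least half the majorant, while $f_n=O(e^{C\sqrt n})$.
\end{proof}

The proof of Proposition~\ref{serre} applies to coherent analytic sheaves, so Theorem~\ref{D} follows. For $p=1$, the variety is a ball quotient and distinct $D_x$ are disjoint points, and the same proof applies.

\section{The converse theorem}

Throughout this section $d>1$ and $L$ satisfies $(*)$. In particular $V$ is anisotropic and $m\ge8$. We may assume $k\ge1$, since otherwise $\mathbf S_L=0$.

Let $\{\varphi_\nu\}$ be an orthonormal basis of $S_L$. For $\Phi\in\mathbf S_L$ we define
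\[
\Lambda(\Phi)=\sum_\nu\int_{H(F)\back H(\A)}\theta(h;\varphi_\nu)\,\overline{\Phi(\varphi_\nu)(h)}\,dh.
\]
This is a closed form on $X$. Its class is the Petersson pairing of $\Theta$ with $\Phi$. We show that the form is harmonic, and then that it is nonzero.

\begin{lemma}\label{harmonic}
We have $\dbar^*\Lambda(\Phi)=0$.
\end{lemma}

\begin{proof}
By Proposition~\ref{adjoint}, $\dbar^*\theta$ is a multiple of $R\theta'$. The function $\theta'$ has moderate growth and $\Phi(\varphi_\nu)$ is cuspidal, so we may integrate by parts. This replaces $R$ by the lowering operator applied to $\Phi(\varphi_\nu)$, which gives zero.
\end{proof}

\subsection{The inner product formula}

We use the following form of the Rallis inner product formula \cite[\S2]{Li}. Let $V$ be anisotropic with $m>4$. For Schwartz functions $\phi_1,\phi_2$ on $V(\A)$ and cusp forms $f_1,f_2$ on $H(\A)$, let $\theta(\phi_i,f_i)$ be the integral of the theta kernel of $\phi_i$ against $\bar f_i$. Then, for suitable Haar measures,
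\begin{equation}\label{rallis}
\big\langle\theta(\phi_1,f_1),\theta(\phi_2,f_2)\big\rangle=\int_{H(\A)}\langle\omega(h)\phi_1,\phi_2\rangle\,\overline{\langle\pi(h)f_1,f_2\rangle}\,dh.
\end{equation}
Here $\pi$ is the right regular representation, and the left side is the inner product on $G(F)\back G(\A)$.

We apply this to the components of $\phi_\infty$ at a base point and sum over them. All forms in $\mathcal A$ generate the same lowest weight module under $H_\infty$, so the archimedean integral factors off. The characters of $K'_\infty$ cancel in the integrand. It therefore suffices to evaluate the integrand at $\mathbf m(e^s)$ with $s\in\R$.

At $\iota_1$, a dilation of the Gaussian integral shows that the normalized matrix coefficient of $\phi_\infty$ is $(\cosh s)^{-m-r}$. That of the cusp form is $(\cosh s)^{-k}$. At the other real places both are $(\cosh s)^{-m}$. So the archimedean integral converges and is positive. Put
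\[
w=\sum_\nu\varphi_\nu\otimes\overline{\Phi(\varphi_\nu)}\in(S_L\otimes\bar{\mathcal A})^{K'}.
\]
We conclude that, for some $C>0$,
\begin{equation}\label{norm}
\|\Lambda(\Phi)\|^2=C\int_{H(\A_f)}\big\langle(\omega\otimes\bar\pi)(h)w,w\big\rangle\,dh.
\end{equation}

\subsection{The finite places}

Normalize the measures so that each $K'_v$ has volume one. Let $\Pi$ be the orthogonal projection of $\mathcal S(V(\A_f))$ onto $S_L$. It is a tensor product of local projections, and it commutes with $K'$. On $(S_L\otimes\bar{\mathcal A})^{K'}$ we define
\[
T_v=\int_{H(F_v)}\Pi\omega(h)\Pi\otimes\bar\pi(h)\,dh.
\]
These operators are self-adjoint and commute with one another. Let $N_v$ be the order of the residue field of $F_v$, and put $\epsilon_v=N_v^{-3}$.

\begin{lemma}\label{local}
The integral defining $T_v$ converges absolutely, and
\[
\|T_v-1\|\le\frac32\left(\Big(\frac{1+\epsilon_v}{1-\epsilon_v}\Big)^2-1\right)\le\frac{48}{49}.
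\]
\end{lemma}

\begin{proof}
For $b\in E_v^\times$ put $\ell(b)=\sum_{\mathfrak p\mid v}f(\mathfrak p/v)\,|\operatorname{ord}_{\mathfrak p}b|$, where $f(\mathfrak p/v)$ is the residue degree. The group $H(F_v)$ acts on the tree of $\operatorname{PGL}_2(F_v)$, and $\mathbf m(b)$ moves the standard vertex by $|\operatorname{ord}_v(b\bar b)|\le\ell(b)$.

If $v$ is split, then $K'_v=\operatorname{GL}_2(\OO_{F_v})$. Otherwise $K'_v$ is the stabilizer of the standard vertex. In both cases $H(F_v)$ is the union of the double cosets $K'_v\mathbf m(b)K'_v$, with $b$ taken modulo units. Counting vertices on a sphere gives
\[
\operatorname{vol}\big(K'_v\mathbf m(b)K'_v\big)\le\tfrac32N_v^{\ell(b)}.
\]

Write $L_v=L_0\oplus L_1$ with $L_0$ self-dual of rank $r_0\ge8$. The local factor of $S_L$ is $\C1_{L_0}\otimes S_{L_1}$. The operator $\omega(\mathbf m(b))$ is a tensor product of unitary dilations, up to a scalar of modulus one. The normalized matrix coefficient of $1_{L_0}$ has absolute value
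\[
|b|_E^{r_0/2}\,\frac{\operatorname{vol}(L_0\cap b^{-1}L_0)}{\operatorname{vol}(L_0)}=N_v^{-r_0\ell(b)/2}.
\]
Hence $\|\Pi\omega(\mathbf m(b))\Pi\|\le N_v^{-4\ell(b)}$.

The trivial double coset contributes the identity to $T_v$. Since $\pi$ is unitary, the others contribute at most $\frac32\sum\epsilon_v^{\ell(b)}$ in norm, where $b$ runs over the nontrivial classes modulo units. The sum is largest when $v$ is split, and then it equals $\big(\frac{1+\epsilon_v}{1-\epsilon_v}\big)^2-1$. Finally, $\epsilon_v\le1/8$.
\end{proof}

\subsection{Proof of the main results}

\begin{theorem}\label{criterion}
The map $\Phi\mapsto[\Lambda(\Phi)]$ from $\mathbf S_L$ to $H^q(X,\VV_a)$ is injective. For a principal part $P$, we have $[\kappa(P)]=0$ if and only if $\{P,\Phi\}=0$ for all $\Phi\in\mathbf S_L$.
\end{theorem}

\begin{proof}
By Lemma~\ref{local}, each $\|T_v-1\|$ is less than one, and $\sum_v\|T_v-1\|$ converges. The integral in \eqref{norm} equals $\langle\prod_vT_v\,w,w\rangle$. As the $T_v$ are commuting self-adjoint operators,
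\[
\|\Lambda(\Phi)\|^2\ge C\prod_v\big(1-\|T_v-1\|\big)\,\|w\|^2.
\]
The right side is positive if $\Phi\ne0$. By Lemma~\ref{harmonic} the form $\Lambda(\Phi)$ is harmonic, so its class is nonzero. This proves injectivity.

Now let $\eta$ run through the linear functionals on $H^q(X,\VV_a)$. The forms $\eta(\Theta)$ make up a subspace of $\mathbf S_L$. A form $\Phi$ orthogonal to this subspace satisfies $[\Lambda(\Phi)]=0$. So the subspace is all of $\mathbf S_L$. By Theorem~\ref{modularity},
\[
\{P,\eta(\Theta)\}=c_0\,\eta([\kappa(P)]),
\]
and the criterion follows.
\end{proof}

Theorem~\ref{C} follows by combining Theorem~\ref{criterion} with Propositions~\ref{serre} and~\ref{deform}.

\end{document}
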